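\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Har}{\mathcal{H}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\pt}{\{\mathrm{pt}\}}
\newcommand{\ddbar}{i\partial\overline\partial}
\newcommand{\rem}{\emph{Remark}: }
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{prop}{Proposition}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{result}{Result}
\newenvironment{demo}{\emph{Proof}. --- }{\hfill $\Box$ \medskip}
\newenvironment{demode}[1]{\emph{Proof #1}. --- }{\hfill $\Box$ \medskip}

\title{K\"ahler rigidity of the punctured four-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

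\begin{document}

\begin{abstract}
We prove that a complete K\"ahler surface homeomorphic to the punctured
four-torus has finite volume, and that each of its compact subsets lies in a
blown-up complex torus. Nothing is assumed about the curvature, the
injectivity radius or the complex structure at infinity. More generally, we
compactify in this sense every complete K\"ahler surface homeomorphic to
$M\# N$, where $M$ maps with degree one to the torus and $N$ is arbitrary.
Gauge theory then shows that the existence of a complete K\"ahler metric on an
open four-manifold depends on its smooth structure, even when the end is
standard.
\end{abstract}

\maketitle

\section{Introduction}

Whether a closed four-manifold carries a K\"ahler metric is a question about
its smooth structure: a K\"ahler surface with $b^+>1$ has a non-zero
Seiberg--Witten invariant \cite{W}, and this often fails for manifolds
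homeomorphic to it. Sometimes the topology even determines the kind of complex
structure. For instance, a compact K\"ahler manifold with the integral
cohomology ring of a torus is a complex torus \cite{C}.

For open manifolds one has to impose a condition at infinity, since a
parallelizable open four-manifold immerses in $\C^2$ \cite{Hi} and so has a
flat K\"ahler metric. If the surface is Stein, the constraints of gauge theory
come back, because Lisca and Mati\'c \cite{LM} embed its compact subsets in
closed K\"ahler surfaces. The natural Riemannian condition, completeness, is
much weaker. It survives the removal of points \cite{Gra}, and it gives no
control of the local geometry. The structure theorems for complete K\"ahler
manifolds \cite{Gr,ABR,NR,NR2} require bounded geometry or some substitute,
such as a plurisubharmonic exhaustion. The compactification theorems
\cite{SY,MZ,NT,MD} require curvature bounds or concavity at infinity. The
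obstructions we know of that need no such hypothesis come from $L^2$ Hodge
theory or harmonic maps, and they do not see the smooth structure. This leaves
open the question whether completeness alone is enough to detect it.

In this article we answer this question, beginning with the torus $T^4$ minus
a point.

\begin{theo}
\label{theo1}
Let $X$ be a complete K\"ahler surface homeomorphic to $T^4\setminus\pt$. Then
$X$ has finite volume, and there is a complex torus $T$ such that every
relatively compact open subset of $X$ is biholomorphic to an open subset of an
iterated blow-up of $T$.

The manifold $T^4\setminus\pt$ has continuum many pairwise non-diffeomorphic
smooth structures which carry no complete K\"ahler metric, for any complex
structure.
\end{theo}

\rem the standard smooth structure does carry such a metric. Indeed, any
compact K\"ahler surface minus a point becomes complete when one adds to its
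K\"ahler form a small multiple of $\ddbar(-\chi\log(-\log|z|^2))$, where $z$ is
a coordinate centred at the point and $\chi$ is a cut-off function. Moreover
every smoothing of $T^4\setminus\pt$ is parallelizable, so it has an incomplete
K\"ahler metric.
\medskip

The obstacle to a direct use of gauge theory is that we know nothing about the
end of $X$. We get around it by constructing closed surfaces which contain
larger and larger parts of $X$. The only input is an energy bound: compactly
supported cohomology classes give holomorphic $1$-forms in $L^2$. In
section~\ref{secindex} we prove a form of the Hodge index theorem on an
arbitrary complete K\"ahler surface, which turns this bound into finiteness of
the volume. It takes the place of Gromov's cup product lemma
\cite{Gr,NR2,NR3}; a related finiteness theorem was proved by Dingoyan
\cite{Di} under a pseudoconcavity assumption.

Once the volume is finite, integration by parts is legitimate, and we show in
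section~\ref{secalb} that the periods of the $L^2$ holomorphic forms make up a
lattice. This gives an Albanese map. It is not proper, but it pushes $X$
forward to a closed current. In section~\ref{seccomp}, Siu's theorem on Lelong
numbers shows that this current is carried by a compact surface, and a degree
computation, as in the compact case \cite{C}, shows that the map is
generically injective. Theorem~\ref{theo1} follows in section~\ref{secproof}.

The argument applies more generally to closed oriented four-manifolds $M$
such that
\begin{equation}
\tag{H}\label{H}
\text{the cup product } \Lambda^4H^1(M;\Z)\longrightarrow H^4(M;\Z)
\text{ is surjective.}
\end{equation}
This holds as soon as $M$ has a map of degree $\pm1$ to $T^4$, for example if
$M$ is a product of two surfaces of positive genus.

\begin{theo}
\label{theo2}
Let $M$ be a closed oriented topological four-manifold satisfying \eqref{H},
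and let $N$ be any oriented topological four-manifold. Let $X$ be a complete
K\"ahler surface homeomorphic to $M\#N$. Then $X$ has finite volume, and there
are a minimal compact K\"ahler surface $Z$ and a holomorphic map
$\pi:X\to Z$ with the following properties.
\begin{enumerate}
\item Outside a proper analytic subset of $X$, the map $\pi$ is an isomorphism
onto an open subset of $Z$ whose complement has measure zero.
\item On each relatively compact open set $U\subset X$, it lifts to an open
embedding of $U$ in an iterated blow-up $Z_U$ of $Z$.
\end{enumerate}
If $b_1(M)=4$, then $Z$ is a complex torus.
\end{theo}

The summand $N$ is unrestricted, as in the theorem of Chodosh and Li \cite{CL}
on complete metrics of positive scalar curvature on $T^n\#N$. The surface $Z_U$
has to depend on $U$, since one may blow up an infinite discrete subset of the
punctured torus.

Theorem~\ref{theo2} makes the Seiberg--Witten invariants of $Z_U$ available, in
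the way that \cite{LM} does for Stein surfaces. In section~\ref{secmono} we
deduce the adjunction inequality on $X$, and we show that the obstruction is
not caused by wild ends.

\begin{theo}
\label{theo3}
There are two homeomorphic compact smooth four-manifolds with boundary $S^3$
such that the interior of the first carries a complete K\"ahler metric and the
interior of the second does not.
\end{theo}

Our proofs depend on first cohomology. They give no information on simply
connected manifolds, and in particular we do not decide whether every exotic
$\R^4$ has a complete K\"ahler metric.

\section{Complete K\"ahler surfaces --- Hodge index}
\label{secindex}

\subsection{Integration by parts}
Manifolds are connected, and have no boundary unless we say so. We use three
classical facts about a complete oriented Riemannian four-manifold
(see \cite{Ga,AV,Gr2}).
\begin{enumerate}
\item[(a)] If $\xi$ is a $3$-form such that $\xi$ and $d\xi$ are integrable,
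then $\int d\xi=0$.
\item[(b)] An $L^2$ form in the kernel of the Hodge Laplacian is closed and
coclosed. In particular, $L^2$ harmonic functions are constant.
\item[(c)] A closed $L^2$ form of degree $1$ is the sum of an $L^2$ harmonic
form and an exact form.
\end{enumerate}

\begin{lemma}
\label{stokes}
On a complete oriented four-manifold of finite volume, let $u$ be a smooth real
function with $du\in L^2$, and let $\xi$ be a closed $3$-form in $L^2$. Then
$\int du\wedge\xi=0$.
\end{lemma}
\begin{demo}
Put $u_k=k\tanh(u/k)$. The form $u_k\xi$ lies in $L^2\subset L^1$, and its
differential $\cosh^{-2}(u/k)\,du\wedge\xi$ is integrable. By (a) this
differential has integral zero. Let $k\to\infty$ and use dominated convergence.
\end{demo}

\subsection{Finiteness of the volume}
Let $\Omega$ be a K\"ahler form on a surface, with volume form
$\vol=\Omega^2/2$. The self-dual forms are spanned by $\Omega$ and the real
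parts of $(2,0)$-forms. The anti-self-dual forms are the primitive real
$(1,1)$-forms. Thus a real $(1,1)$-form $\gamma=h\Omega+\gamma_0$, with
$\gamma_0$ primitive, satisfies
\begin{equation}
\label{square}
\gamma^2=\left(2h^2-|\gamma_0|^2\right)\vol .
\end{equation}
Recall also that the Hodge Laplacian preserves bidegrees.

\begin{prop}
\label{index}
Let $(X,\omega)$ be a complete K\"ahler surface. Let $\theta$ be a smooth closed
semipositive $(1,1)$-form such that
$$\int_X\theta\wedge\omega<\infty,\qquad \theta^2\not\equiv0 .$$
Then the complete K\"ahler metric $\Omega=\omega+\theta$ has finite volume.
\end{prop}
\begin{demo}
All norms are taken with respect to $\Omega$, which is complete because
$\Omega\geq\omega$. Write
$$\gamma=\omega-\theta=h\Omega+\gamma_0$$
with $\gamma_0$ primitive. Since $-\Omega\leq\gamma\leq\Omega$, we have
$|h|\leq1$. By \eqref{square},
$$4\,\omega\wedge\theta=\Omega^2-\gamma^2
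=\left(2(1-h^2)+|\gamma_0|^2\right)\vol .$$
Both terms on the right are non-negative, so
\begin{equation}
\label{bounds}
1-h^2\in L^1,\qquad \gamma_0\in L^2 .
\end{equation}

We first show that $h$ differs from a constant by an $L^2$ function. For a
compactly supported real $1$-form $\xi$, Stokes' formula gives
$\int\gamma\wedge d\xi=0$ and $\int d\xi\wedge d\xi=0$, that is,
$$\int\langle h\Omega,d^+\xi\rangle\,\vol
=\int\langle\gamma_0,d^-\xi\rangle\,\vol,
\qquad \|d^-\xi\|_{L^2}=\|d^+\xi\|_{L^2}.$$
The linear form $d^+\xi\mapsto\int\langle h\Omega,d^+\xi\rangle\,\vol$ is
therefore bounded for the $L^2$ norm. By the Riesz theorem there is an $L^2$
self-dual form
$$\sigma=h_1\Omega+\rho+\overline\rho,\qquad \rho\text{ of type }(2,0),$$
such that $h\Omega-\sigma$ is orthogonal to every $d^+\xi$. The form
$h\Omega-\sigma$ is self-dual and weakly coclosed. Hence it is closed, smooth
and harmonic. Its $(2,0)$-component $-\rho$ is then harmonic and lies in $L^2$,
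so it is closed by (b). It follows that $(h-h_1)\Omega$ is closed, which means
that $h-h_1$ is a constant $c$. Thus $h-c\in L^2$.

Suppose now that the volume is infinite. For every $\epsilon>0$, the sets
$\{|h-c|>\epsilon\}$ and $\{1-h^2>\epsilon\}$ have finite measure, so they do
not cover $X$. Consequently $c=\pm1$. Consider the closed form
$$\kappa=\Omega-c\gamma=k\Omega-c\gamma_0,\qquad k=1-ch=c(c-h).$$
It lies in $L^2$ by \eqref{bounds}. It equals $2\theta$ or $2\omega$, so in
both cases $0<\int\kappa^2<\infty$.

For $u\in C^\infty_c(X)$, write $\ddbar u=(Lu)\Omega+(\ddbar u)_0$, where the
last term is primitive and $L$ is a non-zero constant multiple of the
Laplacian. Stokes' formula and \eqref{square} give
$$\int\kappa^2=\int(\kappa+\ddbar u)^2\leq2\,\|k+Lu\|_{L^2}^2 .$$
An $L^2$ function orthogonal to $L(C^\infty_c)$ is harmonic, hence constant by
(b), hence zero since the volume is infinite. So $L(C_c^\infty)$ is dense in
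$L^2$, and the right-hand side can be made arbitrarily small. This is a
contradiction.
\end{demo}

\section{Holomorphic forms --- Albanese map}
\label{secalb}

In this section and the next, $(X,\omega)$, $M$ and $N$ are as in
theorem~\ref{theo2}. Condition \eqref{H} does not depend on the orientation, so
we may orient $M$ compatibly with the complex structure of $X$.

\subsection{Compactly supported classes}
Let $M^\circ\subset X$ be the open subset corresponding to the complement of a
closed ball in $M$. It is homeomorphic to $M\setminus\pt$, and collapsing its
complement gives a map $p:X\to M$. The groups $H^1_c(M^\circ;\R)$ and
$H^1(M^\circ;\R)$ are both canonically isomorphic to $H^1(M;\R)$. For each
$a\in H^1(M;\R)$ we can therefore choose a smooth closed $1$-form $\phi_a$ with
compact support in $M^\circ$, depending linearly on $a$, whose class on $X$ is
$p^*a$. These forms satisfy
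\begin{equation}
\label{cup0}
\int_X\phi_{a_1}\wedge\phi_{a_2}\wedge\phi_{a_3}\wedge\phi_{a_4}
=\langle a_1a_2a_3a_4,[M]\rangle .
\end{equation}
Every closed $1$-form on $X$ differs from one of the $\phi_a$ by a form which
is exact on $M^\circ$.

Let $\Har^1$ be the space of real $L^2$ harmonic $1$-forms on $(X,\omega)$. By
(b), and since the Laplacian preserves bidegrees, each $\eta\in\Har^1$ is the
real part of a unique closed holomorphic $1$-form $\eta+i\eta'$, and
$\eta'\in\Har^1$. We denote the space of these holomorphic forms by
$\Har^{1,0}$. By (c), we can write
$$\eta_a=\phi_a+du_a\in\Har^1,\qquad \alpha_a=\eta_a+i\eta_a'\in\Har^{1,0},$$
where $\eta_a$ is the orthogonal projection of $\phi_a$ on $\Har^1$.

\begin{lemma}
\label{rank}
There are classes $a,b$ such that $\alpha_a\wedge\alpha_b\not\equiv0$.
\end{lemma}
\begin{demo}
Otherwise the forms $\eta_a$ span at most a real $2$-plane at each point, and
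the product of any three of them vanishes. But $\phi_{a_1}$ has compact
support, so Stokes' formula and \eqref{cup0} give
\begin{equation}
\label{cup1}
\int_X\phi_{a_1}\wedge\eta_{a_2}\wedge\eta_{a_3}\wedge\eta_{a_4}
=\langle a_1a_2a_3a_4,[M]\rangle .
\end{equation}
By \eqref{H}, this number is non-zero for some choice of the $a_j$.
\end{demo}

\begin{cor}
\label{finvol}
Let $\beta_1,\dots,\beta_m\in\Har^{1,0}$, and put
$\theta=i\sum\beta_j\wedge\overline{\beta_j}$. Then $\omega+\theta$ is a
complete K\"ahler metric of finite volume, for which the $\beta_j$ are bounded.
In particular $(X,\omega)$ has finite volume.
\end{cor}
\begin{demo}
Enlarging the family increases the volume, so we may assume that it contains
the pair given by lemma~\ref{rank}. Then $\theta^2\not\equiv0$. The integral
$\int\theta\wedge\omega$ is a constant multiple of
$\sum\|\beta_j\|^2_{L^2(\omega)}$, so proposition~\ref{index} applies. The
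$\beta_j$ are bounded because
$i\beta_j\wedge\overline{\beta_j}\leq\omega+\theta$.
\end{demo}

\subsection{Cup products}
A product of four $L^2$ forms has no reason to be integrable on a general
complete manifold. Here corollary~\ref{finvol} allows us to compute as if $X$
were compact.

\begin{lemma}
\label{cup}
For $a\in H^1(M;\R)$ and $\zeta_1,\zeta_2,\zeta_3\in\Har^1$, the form
$\eta_a\wedge\zeta_1\wedge\zeta_2\wedge\zeta_3$ is integrable, and
$$\int_X\eta_a\wedge\zeta_1\wedge\zeta_2\wedge\zeta_3
=\int_X\phi_a\wedge\zeta_1\wedge\zeta_2\wedge\zeta_3 .$$
In particular,
\begin{equation}
\label{cup2}
\int_X\eta_{a_1}\wedge\eta_{a_2}\wedge\eta_{a_3}\wedge\eta_{a_4}
=\langle a_1a_2a_3a_4,[M]\rangle .
\end{equation}
\end{lemma}
\begin{demo}
By corollary~\ref{finvol}, there is a complete metric of finite volume for
which $\eta_a$ and the $\zeta_j$ are bounded. Then $du_a=\eta_a-\phi_a$ is
bounded too. Apply lemma~\ref{stokes} to $u_a$ and
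$\xi=\zeta_1\wedge\zeta_2\wedge\zeta_3$. Formula \eqref{cup2} then follows from
\eqref{cup1}.
\end{demo}

The summand $N$ may have infinite first Betti number. The next statement says
that it contributes no $L^2$ harmonic form.

\begin{prop}
\label{hodge}
The map $a\mapsto\eta_a$ is an isomorphism from $H^1(M;\R)$ onto $\Har^1$.
\end{prop}
\begin{demo}
It is injective, because the restriction of $\eta_a$ to $M^\circ$ has class
$a$. Let $\zeta\in\Har^1$. After subtracting one of the $\eta_a$, we may assume
that $\zeta=dv$ on $M^\circ$, and we must show that $\zeta=0$. Put
$\beta=\zeta+i\zeta'$. For every $b\in H^1(M;\R)$, lemma~\ref{cup} gives
\begin{align*}
\int_X\alpha_b\wedge\beta\wedge\overline{\alpha_b\wedge\beta}
&=4\int_X\eta_b\wedge\eta_b'\wedge\zeta\wedge\zeta'\\
&=4\int_{M^\circ}\phi_b\wedge\eta_b'\wedge dv\wedge\zeta'=0 .
\end{align*}
The last equality is Stokes' formula, $\phi_b$ having compact support in
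$M^\circ$. The first integrand is non-negative, so $\alpha_b\wedge\beta=0$ for
every $b$. By lemma~\ref{rank}, the $\alpha_b$ span the holomorphic cotangent
space on a non-empty open set. The holomorphic form $\beta$ vanishes there, and
hence everywhere.
\end{demo}

\subsection{The period lattice}
By proposition~\ref{hodge}, taking real parts identifies the complex vector
space $(\Har^{1,0})^*$ with the real dual of $\Har^1$, that is, with
$H_1(M;\R)$. For a loop $c$ in $X$ we have
$\int_c\eta_a=\langle a,p_*c\rangle$. Since $p_*$ is onto $H_1(M;\Z)$, the
periods of $\Har^{1,0}$ form the lattice $H_1(M;\Z)/\text{torsion}$.
Integration from a base point therefore defines a holomorphic map
$$f:X\longrightarrow T$$
to a compact complex torus of dimension $b_1(M)/2$. We have
$H^1(T;\Z)=H^1(M;\Z)$, and $f$ pulls back the translation invariant form of
class $a$ to $\eta_a$.

By lemma~\ref{rank}, $f$ has rank $2$ outside a proper analytic subset. If
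$\omega_T$ is a flat K\"ahler form on $T$, then $\omega+f^*\omega_T$ is
complete and has finite volume, by corollary~\ref{finvol}. For this metric, the
pull-back of every smooth form on $T$ is bounded.

\section{Compactification}
\label{seccomp}

\subsection{Image and degree}
We recall two results on a closed positive current $\Theta$ of bidimension
$(2,2)$ on a complex manifold. By Siu's theorem \cite{Si}, the set where the
Lelong number of $\Theta$ is at least $1$ is analytic, of dimension at most
$2$. By the support theorem \cite[Chap.~III, \S2]{De}, if $\Theta$ is supported
on an irreducible analytic surface $V$, then it is a constant multiple of the
current of integration $[V]$.

\begin{prop}
\label{degree}
The image of $f$ lies in an irreducible compact analytic surface $V\subset T$.
Outside a proper analytic subset of $X$, the map $f$ is an isomorphism onto an
open subset of full measure in the regular part of $V$.
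\end{prop}
\begin{demo}
The formula
$$\Theta(\psi)=\int_Xf^*\psi$$
defines a positive current of bidimension $(2,2)$ on $T$, since $f^*\psi$ is
bounded for a metric of finite volume. This metric is complete, so $\Theta$ is
closed by (a).

If $f$ has rank $2$ at $x$, it maps a small neighbourhood of $x$ onto a smooth
surface $S$, and $\Theta\geq[S]$ near $f(x)$. The Lelong number of $\Theta$ at
$f(x)$ is thus at least $1$. Such points $x$ are dense, so Siu's theorem puts
$f(X)$ inside a compact analytic set of dimension at most $2$. As $X$ is
connected, $f(X)$ lies in one irreducible component $V$, necessarily of
dimension $2$. By the support theorem, $\Theta=d\,[V]$ for some $d>0$.

Let $X_0$ be the set of points where $f$ has rank $2$ and takes a value in the
regular part of $V$. Its complement is a proper analytic subset, and
$f:X_0\to V_{\mathrm{reg}}$ is a local isomorphism. By the change of variables
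formula, almost every point of $V_{\mathrm{reg}}$ has exactly $d$ preimages in
$X_0$. In particular $d$ is an integer. For integral classes $a_1,\dots,a_4$,
formula \eqref{cup2} reads
$$d\int_Va_1\wedge a_2\wedge a_3\wedge a_4=\langle a_1a_2a_3a_4,[M]\rangle .$$
The integral on the left is an integer, and by \eqref{H} the numbers on the
right generate $\Z$. Hence $d=1$.

If two points of $X_0$ had the same image, all nearby points of $V$ would have
at least two preimages. So $f$ is injective on $X_0$, and $f(X_0)$ has full
measure.
\end{demo}

\subsection{Embedding compact subsets}
An embedded resolution of $V\subset T$ is a compact K\"ahler surface. It has a
non-zero holomorphic $2$-form, pulled back from $T$. Let $Z$ be its minimal
model. We use the following standard facts \cite{BHPV}. Blowing up or down a
point of a compact surface preserves the existence of a K\"ahler metric.
Moreover, since $Z$ is minimal of non-negative Kodaira dimension, every
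bimeromorphic map from a smooth compact surface to $Z$ is holomorphic, and is a
composition of blow-downs. If $b_1(M)=4$, then $Z=V=T$.

Composing $f$ with the bimeromorphic map $V\dashrightarrow Z$ gives a
meromorphic map
$$\pi:X\dashrightarrow Z .$$
By proposition~\ref{degree}, there is a proper analytic subset $D\subset X$
such that $\pi$ maps $X\setminus D$ isomorphically onto an open subset of full
measure in $Z$.

\begin{lemma}
\label{embed}
Let $U\subset X$ be open and relatively compact. There are a smooth compact
surface $Z_U$, a bimeromorphic map $Z_U\dashrightarrow Z$ and an open
holomorphic embedding $U\to Z_U$, whose composition is $\pi|_U$.
\end{lemma}
\begin{demo}
We may enlarge $U$ and assume that it is connected. A meromorphic map from a
smooth surface is holomorphic outside a discrete set. It therefore makes sense
to say that it contracts an irreducible curve $C$ to a point, and to speak of
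the order $m(C)\geq0$ to which its Jacobian vanishes along $C$. The curves
contracted by $\pi$ are components of $D$, so only finitely many of them meet
$U$.

Suppose that one of these curves $C$ is contracted to $z$. Blow up $z$ and lift
$\pi$ to the blow-up, as a meromorphic map. The lift sends $C$ into the
exceptional curve, along which the Jacobian of the blow-down vanishes. Thus
$m(C)$ drops by at least $1$. The other orders do not increase, and no new
curve is contracted. After finitely many steps we reach a blow-up $Z'$ of $Z$
such that the lift $\pi':X\dashrightarrow Z'$ contracts no curve meeting $U$.

Let $\Gamma$ be the normalization of the graph of $\pi'|_U$. The projection
$\mu:\Gamma\to U$ is proper, and it is an isomorphism outside a finite set
$P\subset U$. The other projection $\Gamma\to Z'$ has discrete fibres, since a
fibre of positive dimension would give a contracted curve. It is therefore
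open, and locally a finite branched covering. Being injective on a dense open
set, it has local degree $1$ everywhere. As $Z'$ is smooth, it is a local
isomorphism, and then an open embedding.

We may thus regard $\Gamma$ as an open subset of $Z'$. Glue $U$ to
$Z'\setminus\mu^{-1}(P)$ along $U\setminus P=\Gamma\setminus\mu^{-1}(P)$. The
result $Z_U$ is the quotient of $Z'$ in which each of the finitely many compact
sets $\mu^{-1}(x)$, $x\in P$, is collapsed to a point. It is a smooth compact
complex surface containing $U$, and $Z'\to Z_U$ is bimeromorphic.
\end{demo}

\subsection{Conclusion}\mbox{}

\begin{demode}{of theorem \ref{theo2}}
The volume is finite by corollary~\ref{finvol}. By the facts recalled above,
the map $Z_U\dashrightarrow Z$ of lemma~\ref{embed} is a composition of
blow-downs. Hence $\pi$ is holomorphic on every $U$, and so on $X$. This proves
(2). Property (1) and the assertion for $b_1(M)=4$ were noted when we defined
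$Z$ and $\pi$.
\end{demode}

\section{Proof of theorem \ref{theo1}}
\label{secproof}

The first half of theorem~\ref{theo1} is the case $M=T^4$, $N=\R^4$ of
theorem~\ref{theo2}. The second half rests on the following proposition. We
use two theorems of Seiberg--Witten theory (see \cite{W} and
\cite[\S2.4]{GS}): a compact K\"ahler surface with $b^+>1$ has a non-zero
invariant, and all invariants of a connected sum vanish when both summands have
$b^+>0$.

\begin{prop}
\label{definite}
Let $M$ and $N$ be oriented smooth four-manifolds, with $M$ closed and
satisfying \eqref{H}. Suppose that $M\#N$ has a complete K\"ahler metric, for a
complex structure inducing the given orientation. Then every compact domain
$K\subset N$ embeds smoothly, preserving orientation, in a closed
four-manifold $W$ such that $b^+(W)=0$ and $M\#W$ is diffeomorphic to a
K\"ahler surface.
\end{prop}
\begin{demo}
Enlarge $K$ so that its interior contains the ball $B$ used to form the
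connected sum. Choose a relatively compact open set $U\subset M\#N$ containing
the closures of $M^\circ$ and of $K\setminus B$, and embed it in $Z_U$ by
theorem~\ref{theo2}. The complement of $M^\circ$ in $Z_U$ is a compact smooth
manifold with boundary $S^3$, and it contains $K\setminus B$. Gluing $B$ back
gives a closed manifold $W\supset K$ with $Z_U=M\#W$.

Choose $a_1,\dots,a_4\in H^1(M;\R)$ with non-zero product. The six classes
$a_ia_j$ span a subspace of $H^2(M;\R)$ on which the intersection form has
signature $(3,3)$. So $b^+(M)\geq3$, and the K\"ahler surface $Z_U$ has a
non-zero Seiberg--Witten invariant. This forces $b^+(W)=0$.
\end{demo}

If the complex structure induces the opposite orientation, we apply the
proposition after reversing both $M$ and $N$. In either case $K$ embeds in a
closed manifold with definite intersection form. On the other hand, the
theorems of Freedman \cite{F} and Donaldson \cite{Do} produce large exotic
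$\R^4$'s for which this is impossible, and Taubes's theorem \cite{T} shows that
there are many of them. We need the two-parameter family of Gompf \cite{Go},
whose members are end sums of two such manifolds with opposite orientations
(see also \cite[\S9.4]{GS}).

\begin{result}[Freedman, Donaldson, Taubes, Gompf]
There are continuum many pairwise non-diffeomorphic smooth manifolds $R$
homeomorphic to $\R^4$, each containing a connected compact domain which embeds
in no closed oriented smooth four-manifold with definite intersection form.
\end{result}

For each such $R$, the manifold $T^4\#R$ is homeomorphic to $T^4\setminus\pt$.
By proposition~\ref{definite} it has no complete K\"ahler metric.

It remains to count these manifolds. Fix one of them, $X$, and exhaust it by
compact smooth domains $X_j$. If $T^4\#R$ is diffeomorphic to $X$, then $R$ and
$X$ have diffeomorphic ends. So $R$ is obtained from $X$ by replacing some
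$X_j$ by another compact manifold. There are only countably many compact smooth
manifolds, and countably many isotopy classes of gluing maps. Hence only
countably many diffeomorphism types of $R$ give the same $X$, and we obtain
continuum many types of $T^4\#R$. This completes the proof of
theorem~\ref{theo1}.

\section{Monopoles and standard ends}
\label{secmono}

Theorem~\ref{theo2} transfers to $X$ the genus bounds known for closed K\"ahler
surfaces, whatever the smooth structure of $X$.

\begin{cor}
Let $X$ be as in theorem~\ref{theo2}. Every smoothly embedded closed connected
oriented surface $\Sigma\subset X$ of genus $g\geq1$ satisfies
$$2g-2\geq\Sigma\cdot\Sigma+|\langle c_1(X),\Sigma\rangle| .$$
Smooth compact connected complex curves in $X$ minimize the genus in their
homology class.
\end{cor}
\begin{demo}
Both statements hold in compact K\"ahler surfaces with $b^+>1$ \cite{OS}. Apply
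them in $Z_U$, where $U$ contains $M^\circ$, the surfaces under consideration
and a homology between them. Since $U\supset M^\circ$, we have
$b^+(Z_U)\geq3$.
\end{demo}

We finish with the examples of theorem~\ref{theo3}. They are obtained by a
familiar device, the replacement of a Milnor fibre by a contractible manifold.
Let $F$ be the Milnor fibre of the singularity $x^2+y^3+z^{13}=0$. It is simply
connected, its intersection form is unimodular with $b^+=4$ and $b^-=20$, and
its boundary is the Brieskorn sphere $\Sigma(2,3,13)$. By Akbulut and Kirby
\cite{AK}, this homology sphere also bounds a compact contractible smooth
four-manifold $C$.

\begin{lemma}
\label{example}
There is a smooth projective surface $S$ which satisfies \eqref{H} and contains
$F$.
\end{lemma}
\begin{demo}
Let $E$ be an elliptic curve. On $E^3$, consider the exterior product $\mathcal
L$ of three line bundles of degrees $30$, $30$ and $31$. It is very ample, and
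its sections generate the jets of order $25$ at any point. Our singularity has
Milnor number $24$, so it is determined by its jet of order $25$. Some divisor
of $|\mathcal L|$ therefore has this singularity. A general nearby divisor $S$
is smooth and connected, and it meets the Milnor ball in a copy of $F$. The
three projections $S\to E^2$ have degrees $30$, $30$ and $31$. Hence the image
of the cup product in \eqref{H} contains both $30$ and $31$.
\end{demo}

\begin{demode}{of theorem \ref{theo3}}
Orient $C$ so that $\partial C=\partial F$, and put
$$M=(S\setminus\mathrm{int}\,F)\cup C,\qquad Q=4\,\CP^2\,\#\,21\,\CPb .$$
The smooth manifolds $F\#\CPb$ and $C\#Q$ are simply connected and have the same
homology sphere as boundary. Their intersection forms are odd and indefinite,
with the same rank and signature, and so they are isomorphic. By Freedman's
classification \cite{F,Bo}, the two manifolds are homeomorphic relative to the
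boundary. Thus the K\"ahler surface $S\#\CPb$ is homeomorphic to $M\#Q$. It
follows that $M$ satisfies \eqref{H}.

Remove a ball from each of these two closed manifolds. The interior of the
first is a punctured compact K\"ahler surface, which has a complete K\"ahler
metric by the remark following theorem~\ref{theo1}. The interior of the second
is $M\#N$, with $N=Q\setminus\pt$. Now $N$ contains spheres of square $+1$ and
$-1$, so a connected compact domain containing both embeds in no closed
manifold with definite form. By proposition~\ref{definite}, $M\#N$ has no
complete K\"ahler metric, for either orientation.
\end{demode}

\end{document}
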